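\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{paso}{Step}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}

\newcommand\cC{{\mathcal C}}
\newcommand\cE{{\mathcal E}}
\newcommand\CC{{\mathbb C}}
\newcommand\RR{{\mathbb R}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\PP{{\mathbb P}}
\newcommand\AAA{{\mathbb A}}
\newcommand\DD{{\mathbb D}}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\title[Depth of characters of plane curves]
{A sublinear bound for the depth of characters of plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

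\begin{document}
\begin{abstract}
Consider a reduced plane curve of degree $n$ and class $n^*$, with arbitrary
singularities. We prove that a non-coordinate character of depth $d$ satisfies
the sharp inequality $(d+1)(n+n^*)\leq n^2$. We also prove that, for a torsion
character of this kind, $d+1\leq(6n)^{2/3}$ unless all of its first cohomology
comes from one orbifold pencil. In particular, every root of the Alexander
polynomial of an irreducible curve has multiplicity less than $(6n)^{2/3}$.
\end{abstract}
\maketitle

\section{Introduction}

Let $\cC=\cC_1\cup\dots\cup\cC_r\subset\PP^2$ be a reduced complex curve of
degree $n$, let $X:=\PP^2\setminus\cC$, and let $\gamma_i$ be a meridian of
$\cC_i$. The \emph{depth} of a character $\chi:\pi_1(X)\to\CC^*$ is
$$d(\chi):=\dim H^1(X;\CC_\chi).$$
Away from the trivial character, the characteristic variety $\Char_k(\cC)$ is
the locus $d(\chi)\geq k$. One often removes a transversal line as well, as
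in~\cite{ACC}. Its meridian is central, so this locus does not change. We call
$\chi$ \emph{non-coordinate} if $\chi(\gamma_i)\neq1$ for every $i$.

The components of $\Char_k(\cC)$ are subtori translated by torsion points, and
those of positive dimension come from orbifold pencils \cite{Arapura,ACM}. The
isolated points are much less understood. For a given curve they can be
computed from the position of the singularities: see \cite{Libgober-char} for
the non-coordinate ones, and \cite{ACC,Artal} for the essential coordinate
ones. These methods do not tell how large the depth can be. To pose that
question one has to set pencils aside, since $n$ concurrent lines already have
characters of depth $n-2$.

\begin{definition}
Let $\chi$ be a torsion character with image $G$, and let $Z$ be a smooth
projective $G$-equivariant model of the associated cyclic cover of $X$. We say
that $\chi$ is \emph{of pencil type} if there is a $G$-equivariant morphism
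$Z\to B$ onto a smooth curve, with connected fibers, such that the whole
eigenspace $H^1(Z;\CC)_\chi$ is pulled back from $B$.
\end{definition}

If this eigenspace is not zero, then $G$ acts faithfully on $B$, and
$X\to B/G\cong\PP^1$ is an orbifold pencil in the sense of~\cite{ACL}.

For an irreducible curve, the depths are the multiplicities of the roots of the
Alexander polynomial. How large they can be is a problem which goes back to
Zariski's work on cyclic multiple planes~\cite{Zariski}; see
\cite[Problem~2.1]{Libgober-problems}. The divisibility theorem
of~\cite{Libgober-Duke} gives the bound $n-2$. For curves with nodes and cusps,
Cogolludo and Libgober~\cite{CL} improved it by means of Mordell--Weil groups,
and Kloosterman~\cite{Kloosterman} improved it further by means of syzygies.
All these bounds are linear in $n$. Our main result is a sublinear bound, with
no hypothesis on the singularities, on the number of components, or on the order
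of the character.

\begin{theorem}\label{thm-main}
Let $\chi$ be a non-coordinate torsion character of a reduced plane curve of
degree $n$. If $\chi$ is not of pencil type, then
$$d(\chi)+1\leq(6n)^{2/3}.$$
\end{theorem}

Thus, when $k+1>(6n)^{2/3}$, every non-coordinate component of $\Char_k(\cC)$,
isolated or not, comes from an orbifold pencil.

\begin{corollary}\label{cor-alex}
Every root of the Alexander polynomial of an irreducible plane curve of
degree~$n$ has multiplicity at most $(6n)^{2/3}-1$.
\end{corollary}

Our second result is an inequality of Pl\"ucker type. Let $n^*$ be the
\emph{class} of $\cC$, that is, the sum of the degrees of the duals of its
components. A line has class~$0$.

\begin{theorem}\label{thm-class}
Every non-coordinate character $\chi$ of a reduced plane curve satisfies
$$\bigl(d(\chi)+1\bigr)(n+n^*)\leq n^2.$$
\end{theorem}

Equality holds for Zariski's sextic with six cusps on a conic, for the sextics
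with eight and nine cusps, and for irreducible curves of arbitrarily large
degree. By contrast, we do not expect the exponent $2/3$ to be optimal. The
right-hand side of Theorem~\ref{thm-main} may well be replaceable by a constant,
and we do not prove this.

In Section~\ref{sec-forms} we attach a nef divisor class to each element of
$H^1(X;\CC_\chi)$ and average its self-intersection. The averaging is the one
behind Welch's bound~\cite{Welch}. For depth one, the outcome is close to the
criteria of Nori~\cite{Nori} and Degtyarev~\cite{Degtyarev}. A related height
pairing appears in~\cite{Kloosterman-lattices}. Section~\ref{sec-class} contains
the proof of Theorem~\ref{thm-class}. In Section~\ref{sec-count} we show that
the resolution of a curve with a non-coordinate character of depth $d$ has
$O(n^2/d)$ rupture components. In Section~\ref{sec-pencil} we show that it has
at least $d^2/3$ of them if $d\geq 9$ and the character is not of pencil type.
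Theorem~\ref{thm-main} follows by comparing the two estimates.
Section~\ref{sec-appl} deals with Alexander polynomials, Mordell--Weil ranks and
coordinate characters.

\section{Hermitian forms attached to a character}\label{sec-forms}

Let $Y\to\PP^2$ be obtained by successively blowing up the points where the
reduced total transform of $\cC$ does not have normal crossings. In particular,
the nodes of $\cC$ are not blown up. Let $L$ be the pull-back of a line and
$\tilde\cC$ the strict transform of $\cC$.

\begin{notation}
The letter $P$ stands for a singular point of $\cC$, and $Q$ for a center of a
blow-up, possibly infinitely near. We write $Q'\geq Q$ if $Q'$ is equal or
infinitely near to $Q$. We denote by
\begin{enumerate}
\item $m_Q\geq1$ and $b_Q$ the multiplicity and the number of branches at $Q$ of
the strict transform of $\cC$;
\item $\varepsilon_Q\in\{0,1,2\}$ the number of exceptional curves through $Q$;
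we call $Q$ \emph{free} if $\varepsilon_Q=1$ and \emph{satellite} if
$\varepsilon_Q=2$;
\item $E_Q$ and $\cE_Q$ the strict and total transforms in $Y$ of the exceptional
curve of $Q$;
\item $v_Q$ the number of points where $E_Q$ meets the rest of the total
transform of $\cC$; we call $E_Q$ a \emph{rupture component} if $v_Q\geq3$.
\end{enumerate}
Finally, we put
$$t_Q:=\sum_{Q'\geq Q}\max\{v_{Q'}-2,0\},\qquad
c_P:=\sum_{Q\geq P}m_Q^2\,\frac{t_Q}{t_Q+1},$$
with $c_P=0$ if $P$ is a node.
\end{notation}

Let $\chi\neq1$ be a torsion character with image $G$, also regarded as a
faithful character of $G$, and let $X_\chi\to X$ be the associated cover. The
normalization $Z_0$ of $Y$ in $X_\chi$ has only cyclic quotient singularities.
Let $Z\to Z_0$ be its minimal resolution, let $p:Z\to Y$ be the projection, and
put $W:=H^1(Z;\CC)_\chi$. The next lemma is well known;
cf.~\cite{Libgober-char,Sakuma}.

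\begin{lemma}\label{lem-gysin}
If exactly $u$ of the values $\chi(\gamma_i)$ are equal to $1$, then
$$\dim W\leq d(\chi)\leq\dim W+u.$$
\end{lemma}

\begin{proof}
We have $d(\chi)=\dim H^1(X_\chi;\CC)_\chi$ and an equivariant exact sequence
$$0\to H^1(Z;\CC)\to H^1(X_\chi;\CC)\to\bigoplus_D\CC\cdot D\to H^2(Z;\CC),$$
where $D$ runs over the components of $Z\setminus X_\chi$. The curves contracted
to points of $\PP^2$ have independent classes. Hence the kernel of the last map
injects into the sum over the curves which dominate some $\cC_i$. The group $G$
permutes the curves over $\cC_i$ transitively, so they contribute at most one
dimension to the $\chi$-eigenspace. They contribute nothing if their stabilizer
is non-trivial, as happens when $\chi(\gamma_i)\neq1$.
\end{proof}

For the rest of this section $\chi$ is non-coordinate, so that
$d:=d(\chi)=\dim W$. Write $w\in W$ as $\omega+\bar\eta$, where $\omega$ and
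$\eta$ are holomorphic eigenforms for $\chi$ and $\bar\chi$ respectively. The
form
$$T(w):=\sqrt{-1}\,(\omega\wedge\bar\omega+\eta\wedge\bar\eta)$$
is closed, semipositive and $G$-invariant. It vanishes on the curves contracted
by $Z\to Z_0$, because they are rational. Since
$H^2(Z_0;\RR)^G=H^2(Y;\RR)$, its class is $p^*N(w)$ for a unique
$N(w)\in H^2(Y;\RR)$. We write
$$N(w)=h(w)L-\sum_Qh_Q(w)\,\cE_Q.$$
Here $h(w)=N(w)\cdot L$ and $h_Q(w)=N(w)\cdot\cE_Q$ are positive semidefinite
Hermitian forms on $W$.

\begin{lemma}\label{lem-forms}
The form $h$ is positive definite, and the following hold.
\begin{enumerate}
\item $\sum_Qh_Q(w)^2\leq h(w)^2$ for every $w\in W$.
\item $N(w)\cdot\tilde\cC=0$ for every $w\in W$, that is, $\sum_Qm_Qh_Q=nh$.
\item The form $w\mapsto N(w)\cdot E_Q$ has rank at most $\max\{v_Q-2,0\}$.
Consequently $\rank h_Q\leq t_Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
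If $h(w)=0$, then $\omega$ and $\eta$ vanish on the preimage of a general line,
and so $w=0$. Part (1) says that $N(w)^2\geq0$, which holds because
$\int_ZT(w)\wedge T(w)\geq0$.

If a curve in $Z$ is fixed pointwise by some $g\neq1$ in $G$, then $\omega$ and
$\eta$ restrict to zero on it, since $\chi(g)\neq1$. This proves (2). It also
proves the first claim of (3) when $p$ is ramified along $E_Q$.

Otherwise, let $D$ be the normalization of the union of the curves which
dominate $E_Q$. It is a possibly disconnected $G$-cover of $E_Q\cong\PP^1$,
branched at $s\leq v_Q$ points. As $\chi$ is faithful, an Euler characteristic
count gives $\dim H^1(D;\CC)_\chi=\max\{s-2,0\}$. The number $N(w)\cdot E_Q$
depends only on the image of $w$ in this space. The last claim follows because
$\cE_Q$ is a combination of the $E_{Q'}$ with $Q'\geq Q$.
\end{proof}

\begin{proposition}\label{prop-basic}
If $\cC$ has a non-coordinate torsion character of depth $d$, then
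$$\sum_Pc_P\geq n^2-\frac{n^2}{d+1}.$$
\end{proposition}

\begin{proof}
We may assume $d\geq1$. Use $h$ to identify Hermitian forms on $W$ with
self-adjoint operators. For such a form $A$, the mean value of $A(w)^2$ on the
unit sphere is $\bigl((\tr A)^2+\tr A^2\bigr)/(d(d+1))$. So
Lemma~\ref{lem-forms}(1) gives
$$\sum_Q\bigl((\tr h_Q)^2+\tr h_Q^2\bigr)\leq d(d+1).$$
If $t_Q=0$, then $h_Q=0$. If $t_Q>0$, then $\tr h_Q^2\geq(\tr h_Q)^2/t_Q$,
because $\rank h_Q\leq t_Q$. By Lemma~\ref{lem-forms}(2) and the Cauchy--Schwarz
inequality,
\begin{align*}
n^2d^2=\Bigl(\sum_Qm_Q\tr h_Q\Bigr)^2
&\leq\Bigl(\sum_Pc_P\Bigr)\sum_{t_Q>0}\frac{t_Q+1}{t_Q}(\tr h_Q)^2\\
&\leq d(d+1)\sum_Pc_P.\qedhere
\end{align*}
\end{proof}

\section{Depth and class}\label{sec-class}

Let $\mu_P$ be the Milnor number of $\cC$ at $P$, and put
$\kappa_P:=\mu_P+m_P-1$. We will use the following classical formulas,
see~\cite{Wall}. In the last two, $P$ is not a node.
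\begin{align}
n+n^*&=n^2-\sum_P\kappa_P,\label{eq-plucker}\\
\mu_P&=\sum_{Q\geq P}m_Q(m_Q-1)-b_P+1,\label{eq-milnor}\\
m_P-b_P&=\sum_{Q>P\text{ satellite}}m_Q.\label{eq-sat}
\end{align}
Formula \eqref{eq-sat} is obtained by intersecting $\tilde\cC$ with
\begin{equation}\label{eq-reduced}
\sum_{Q\geq P}E_Q=\sum_{Q\geq P}(1-\varepsilon_Q)\,\cE_Q.
\end{equation}

Note that $v_Q$ is the number of distinct tangent lines of the total transform
at $Q$. We call $Q$ an \emph{end} if $v_Q=1$. An end is never a satellite point.
There is exactly one center $Q^+$ in the first neighborhood of an end $Q$, and
$t_Q=t_{Q^+}$. If $Q$ is a free end, every branch through $Q$ is tangent to the
exceptional curve through $Q$. Hence $Q^+$ is a satellite point, and
\begin{equation}\label{eq-drop}
\text{\parbox{0.82\textwidth}{each branch through a free end $Q$ has strictly
smaller multiplicity at $Q$ than at the preceding center.}}
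\end{equation}

\begin{lemma}\label{lem-t}
One has $t_Q\leq m_Q+\varepsilon_Q-1$ if $Q$ is an end, and
$t_Q\leq m_Q+\varepsilon_Q-2$ otherwise. In particular $t_Q\leq m_Q$.
\end{lemma}

\begin{proof}
The curves $E_{Q'}$ with $Q'\geq Q$ form a tree, which meets the rest of the
total transform in $b_Q+\varepsilon_Q$ points. Hence
$\sum_{Q'\geq Q}(v_{Q'}-2)=b_Q+\varepsilon_Q-2$, and
$$t_Q=b_Q+\varepsilon_Q-2+\#\{\text{ends }Q'\geq Q\}.$$
Every end $Q'>Q$ is free and lies on some branch through $Q$. By
\eqref{eq-drop}, a branch of multiplicity $m$ at $Q$ passes through at most
$m-1$ of these ends. So there are at most $m_Q-b_Q$ ends $Q'>Q$.
\end{proof}

\begin{lemma}\label{lem-kappa}
One has $c_P\leq\kappa_P$. If $P$ is not a node and $t_P\leq m_P-2$, then
$c_P\leq\kappa_P-1$.
\end{lemma}

\begin{proof}
We may assume that $P$ is not a node. Put
$$x_Q:=m_Q^2\,\frac{t_Q}{t_Q+1}-m_Q(m_Q-1).$$
By \eqref{eq-milnor} and \eqref{eq-sat},
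$$c_P-\kappa_P=\sum_{Q\geq P}x_Q-\sum_{Q>P\text{ satellite}}m_Q.$$
We have $x_Q\leq-1$ if $t_Q\leq m_Q-2$, and $x_Q=0$ if $t_Q=m_Q-1$. In the
remaining case $t_Q=m_Q$ we have $x_Q=m_Q/(m_Q+1)\leq m_Q/2$.

By Lemma~\ref{lem-t}, this last case only occurs at satellite points and at free
ends. If it occurs at a free end $Q$, then $m_Q=t_{Q^+}\leq m_{Q^+}$, and so
$x_Q\leq m_{Q^+}/2$. The map $Q\mapsto Q^+$ from free ends to satellite points
is injective. Therefore the positive $x_Q$ add up to at most the sum of the
multiplicities of the satellite points, and both claims follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-class}]
Torsion points are dense in every component of $\Char_k(\cC)$, and being
non-coordinate is an open condition. Hence we may assume that $\chi$ is torsion.
By \eqref{eq-plucker}, Lemma~\ref{lem-kappa} and Proposition~\ref{prop-basic},
\[
n+n^*\leq n^2-\sum_Pc_P\leq\frac{n^2}{d(\chi)+1}.\qedhere
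\]
\end{proof}

\begin{example}
A sextic whose only singularities are six cusps on a conic, eight cusps, or nine
cusps has a character of depth $1$, $2$ or $3$ respectively~\cite{Zariski}. The
classes are $12$, $6$ and $3$, and
$$2\,(6+12)=3\,(6+6)=4\,(6+3)=36.$$
Taking the preimage under a general endomorphism of $\PP^2$ given by forms of
degree $k$ multiplies $n^2$ and $\sum\kappa_P$ by $k^2$, and does not lower the
depth. So equality holds in Theorem~\ref{thm-class}, with each of these depths,
in every degree $6k$.
\end{example}

\section{Counting singular points}\label{sec-count}

Let $\rho$ denote the number of rupture components in $Y$.

\begin{proposition}\label{prop-upper}
If $\cC$ has a non-coordinate torsion character of depth $d$, then
$$\rho\leq\sum_P(m_P-1)\leq\frac{10\,n^2}{d+1}+72.$$
\end{proposition}

We use the orbifold Bogomolov--Miyaoka--Yau inequality in the form given by
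Langer \cite[Theorem~0.1]{Langer}: if $(S,D)$ is a log canonical projective
surface pair and a multiple of $K_S+D$ is effective, then
\begin{equation}\label{eq-langer}
(K_S+D)^2\leq3\,e_{\rm orb}(S,D).
\end{equation}
For smooth $S$, the number $e_{\rm orb}(S,D)$ is a weighted Euler characteristic
of $S$. We only need the following weights:
\begin{itemize}
\item $1$ outside $D$, and $1-a$ at a smooth point of the support of $D$ where
the coefficient is $a$;
\item $0$ at a normal crossing which involves a component with coefficient~$1$;
\item $1/(2g_P)$ at a point $P$ near which $D=\frac12\{f=0\}$ and $f$ has a simple
singularity. Here $g_P$ is the order of the local fundamental group of the
Du Val point $z^2=f$. Thus $g_P=k+1$ for type $\AAA_k$, and $g_P\geq8$ for the
other types.
\end{itemize}
Define
$$
V_P:=\begin{cases}
\frac65\bigl(\mu_P+1-\frac1{g_P}\bigr)&\text{if $P$ is simple,}\\[4pt]
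\frac65(\mu_P+1)-\frac15\sum_{Q\geq P}(m_Q+2\varepsilon_Q-4)^2&\text{otherwise.}
\end{cases}
$$

\begin{lemma}\label{lem-bmy}
Every reduced curve of degree $n$ satisfies $\sum_PV_P\leq n^2+\frac{36}5$.
\end{lemma}

\begin{proof}
Let $S$ be obtained from $\PP^2$ by blowing up only the centers which lie over
non-simple singular points. In this proof $Q$ runs over those centers. Let
$\cC'$ be the strict transform of $\cC$ in $S$, let $\Gamma$ be the pull-back of
a general cubic, and put
$$D:=\Gamma+\tfrac12\,\cC'+\sum_QE_Q.$$
The pair $(S,D)$ is log canonical, and $K_S+\Gamma\sim\sum_Q\cE_Q$ is effective.
By \eqref{eq-reduced},
$$K_S+D\equiv\frac n2L-\frac12\sum_Q(m_Q+2\varepsilon_Q-4)\,\cE_Q.$$
The Euler characteristic of $\cC$ is $3n-n^2+\sum\mu_P$. The cubic has Euler
characteristic zero and meets $\cC$ in $3n$ points. Therefore
\begin{align*}
e_{\rm orb}(S,D)&=\bigl(3-e(\cC)+3n\bigr)
+\frac{e(\cC)-\#\Sing\cC-3n}2+\sum_{P\text{ simple}}\frac1{2g_P}\\
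&=3+\frac{n^2}2-\sum_P\frac{\mu_P+1}2+\sum_{P\text{ simple}}\frac1{2g_P}.
\end{align*}
Now multiply \eqref{eq-langer} by $4/5$.
\end{proof}

\begin{lemma}\label{lem-surplus}
Every singular point satisfies $V_P-c_P\geq(m_P-1)/10$.
\end{lemma}

\begin{proof}
For a node, $V_P=9/5$ and $c_P=0$. For a point of type $\AAA_k$ with $k\geq2$,
Lemma~\ref{lem-kappa} gives
$$V_P-c_P\geq\frac{k+1}5-\frac6{5(k+1)}\geq\frac15.$$
For a simple triple point, $V_P-\kappa_P\geq\frac{\mu_P}5-\frac{19}{20}$, which
suffices if $\mu_P\geq6$. Points of type $\DD_4$ or $\DD_5$ are not ends. For
them $c_P\leq\kappa_P-1$ by Lemmas~\ref{lem-t} and~\ref{lem-kappa}, and this
suffices again.

Suppose that $P$ is not simple, and write $m:=m_P\geq3$. In the sums below
$Q\geq P$. Using \eqref{eq-milnor} and \eqref{eq-sat} for the first equality, we
have
\begin{align*}
\mu_P&=\sum_Qm_Q^2-2m+1-\sum_{Q\text{ free}}m_Q,\\
\sum_Q(m_Q+2\varepsilon_Q-4)^2&=\sum_Qm_Q^2-8m+16-4\sum_{Q\text{ free}}(m_Q-1).
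\end{align*}
It follows that
$$5(V_P-\kappa_P)=m-4+\sum_{Q\text{ free}}(3m_Q-4).$$
The only negative terms in the sum come from free centers with $m_Q=1$. At such
a center the strict transform is a smooth branch. It is tangent to the
exceptional curve, since otherwise $Q$ would not be blown up. So $Q$ is a free
end, at which the multiplicity of this branch drops to $1$ by \eqref{eq-drop}.
This happens at most once on each singular branch of $(\cC,P)$, and never on a
smooth one. There are at most $m/2$ singular branches, and hence
\begin{equation}\label{eq-surplus}
5(V_P-\kappa_P)\geq\frac m2-4+\sum_{Q\text{ free},\ m_Q\geq2}(3m_Q-4).
\end{equation}

If $t_P\leq m-2$, then $c_P\leq\kappa_P-1$, and so $5(V_P-c_P)\geq m/2+1$.
Otherwise $t_P=m-1$ and $P$ is an end, by Lemma~\ref{lem-t}. We claim that the
free center $P^+$ has multiplicity at least $3$. For $m\geq4$ this holds because
$m_{P^+}\geq t_{P^+}=m-1$. For $m=3$ it holds because a triple point with no
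infinitely near triple point is simple. Thus the sum in \eqref{eq-surplus} is at
least $5$, and once more $5(V_P-c_P)\geq m/2+1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-upper}]
If $P$ is not a node, there are at most $t_P\leq m_P-1$ rupture components
over~$P$. This gives the first inequality. By Lemmas~\ref{lem-surplus}
and~\ref{lem-bmy} and Proposition~\ref{prop-basic},
\[
\frac1{10}\sum_P(m_P-1)\leq\sum_PV_P-\sum_Pc_P\leq\frac{n^2}{d+1}+\frac{36}5.
\qedhere
\]
\end{proof}

\section{Characters which are not of pencil type}\label{sec-pencil}

The next estimate involves neither the degree nor the multiplicities of the
curve.

\begin{proposition}\label{prop-lower}
If $\cC$ has a non-coordinate torsion character $\chi$ of depth $d\geq9$ which is
not of pencil type, then
$$\rho\geq1+\frac{(d+1)^2}3.$$
\end{proposition}

We will estimate the rank of a map from Hermitian matrices to $H^{1,1}(Z)$. This
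map was used in \cite{CP,CMP} to obtain lower bounds for $h^{1,1}$ which are
linear in the irregularity. Step~\ref{step-type} below is de Franchis' argument,
cf.~\cite{CC,Kulikov}. Step~\ref{step-basis} is a normalization in the manner of
Kempf and Ness~\cite{KN}.

Two non-zero holomorphic $1$-forms on $Z$ will be called \emph{proportional} if
their wedge product is zero. This is an equivalence relation. By the
Castelnuovo--de Franchis theorem \cite[Chapter~IV]{BHPV}, a space of proportional
forms of dimension at least two is pulled back by a morphism $Z\to B$ onto a
curve, with connected fibers. The forms determine the fibers. So the morphism is
equivariant if the space is $G$-stable. For holomorphic $2$-forms we use the
inner product $\langle\sigma,\tau\rangle:=\int_Z\sigma\wedge\bar\tau$.

\begin{proof}[Proof of Proposition~\ref{prop-lower}]
The faithful characters $\psi$ of $G$ are the Galois conjugates of $\chi$. They
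all have depth $d$. None is of pencil type, because the cohomology pulled back
from a curve is defined over $\QQ$.

\begin{paso}\label{step-type}
For each faithful $\psi$, one of the spaces $H^{1,0}(Z)_\psi$ and
$H^{1,0}(Z)_{\bar\psi}$ is zero.
\end{paso}

If $\omega$ is in the first space and $\eta$ in the second, then
$\omega\wedge\eta$ is an invariant holomorphic $2$-form. It vanishes, since $Z/G$
is rational. If both spaces were non-zero, their sum would therefore consist of
proportional forms. Its dimension is at least $d/2$, so $\psi$ would be of pencil
type.

Replacing $\chi$ by $\bar\chi$ if necessary, we assume from now on that $W$
consists of holomorphic forms.

\begin{paso}\label{step-four}
A subspace $W_0\subset W$ of proportional forms has dimension at most $4$.
\end{paso}

We may assume that $W_0$ is non-zero and is pulled back by an equivariant
morphism $Z\to B$. Then $G$ acts faithfully on $B$ and $B/G\cong\PP^1$. Let
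$g_1,\dots,g_s\in G\setminus\{1\}$ be the local monodromies at the branch points,
so that $\dim W_0\leq s-2$.

For a faithful $\psi$ write $\psi(g_j)=\exp(2\pi\sqrt{-1}\,a_j)$ with $0<a_j<1$.
By the Chevalley--Weil formula, the two Hodge numbers of $H^1(B;\CC)_\psi$ are
$\sum a_j-1$ and $\sum(1-a_j)-1$. One of them is zero by Step~\ref{step-type}.
Hence
$$\sum_{j=1}^s|1-\psi(g_j)|\leq2\pi\sum_{j=1}^s\min\{a_j,1-a_j\}\leq2\pi.$$
For fixed $j$, the product of the numbers $1-\psi(g_j)$ over all faithful $\psi$
is a non-zero integer. So the arithmetic mean of their absolute values is at
least $1$. Averaging over $\psi$ gives $s\leq2\pi$, that is, $s\leq6$.

\begin{paso}\label{step-basis}
There is a basis $\omega_1,\dots,\omega_d$ of $W$ such that
\begin{equation}\label{eq-balanced}
\sum_j\langle\omega_i\wedge\omega_j,\omega_k\wedge\omega_j\rangle
=(d-1)\,\delta_{ik}.
\end{equation}
\end{paso}

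Fix an inner product on $W$. Consider the function
$\Lambda:=\sum_{i,j}\|\omega_i\wedge\omega_j\|^2$ on the $SL(W)$-orbit of an
orthonormal basis. It is unchanged when the basis is recombined by a unitary
matrix. By the singular value decomposition, we may compute it assuming that
$\omega_i=\lambda_iu_i$, where $(u_i)$ is orthonormal,
$\lambda_1\geq\dots\geq\lambda_d>0$ and $\prod\lambda_i=1$.

By Step~\ref{step-four} and compactness, there is $c>0$ such that
$\sum_{j=2}^5\|u_1\wedge u_j\|^2\geq c$ for all orthonormal bases. Thus
$\Lambda\geq c\,\lambda_1^2\lambda_5^2$. Since
$1\leq\lambda_1^4\lambda_5^{d-4}$, $\lambda_1\geq1$ and $d\geq9$, we have
$\lambda_5\geq\lambda_1^{-4/5}$. It follows that
$\Lambda\geq c\,\lambda_1^{2/5}$, so $\Lambda$ is proper and attains a positive
minimum.

At the minimum, the derivative of $\Lambda$ vanishes along every traceless
matrix. This means that the left-hand side of \eqref{eq-balanced} is a scalar
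matrix. Rescaling the basis gives \eqref{eq-balanced}.

\begin{paso}\label{step-hodge}
For $x\in\CC^d$ put $\omega_x:=\sum x_i\omega_i$. If $x$ and $y$ are unit
vectors, then
\begin{equation}\label{eq-decomposable}
\|\omega_x\wedge\omega_y\|^2\leq\frac{2(d-1)}d.
\end{equation}
\end{paso}

Let $N_{ij}\in H^{1,1}(Z)$ be the class of
$\sqrt{-1}\,\omega_i\wedge\bar\omega_j$. Then
\begin{equation}\label{eq-product}
N_{ij}\cdot N_{kl}=\langle\omega_i\wedge\omega_k,\omega_j\wedge\omega_l\rangle.
\end{equation}
A Hermitian matrix $A$ defines a real class $N_A:=\sum A_{ij}N_{ij}$. Put
$\beta(A,A'):=N_A\cdot N_{A'}$. By \eqref{eq-balanced} we have
$\beta(I,A)=(d-1)\tr A$. In particular $\beta(I,I)>0$, and by the Hodge index
theorem $\beta$ is negative semidefinite on traceless matrices.

For a unit vector $x$, write $xx^*=\frac1dI+A_x$ with $A_x$ traceless. Then
$$\|\omega_x\wedge\omega_y\|^2=\beta(xx^*,yy^*)=\frac{d-1}d+\beta(A_x,A_y).$$
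Taking $y=x$ gives $\beta(A_x,A_x)=-(d-1)/d$. Now \eqref{eq-decomposable}
follows from the Cauchy--Schwarz inequality for $-\beta$.

\begin{paso}\label{step-rank}
The form $\beta$ has rank at least $1+(d+1)^2/3$.
\end{paso}

With respect to the inner product $\tr(AA')$, the form $\beta$ has the eigenvalue
$d-1$ on $I$, and eigenvalues $-\nu_1,\dots,-\nu_{d^2-1}$ on traceless matrices.
By \eqref{eq-product} and \eqref{eq-balanced}, its trace is
$\sum_{i,j}N_{ij}\cdot N_{ji}=-d(d-1)$. Hence
\begin{equation}\label{eq-trace}
\sum_a\nu_a=d^2-1.
\end{equation}
The sum of the squares of all the eigenvalues is
$$\Sigma:=\sum_{i,j,k,l}
\bigl|\langle\omega_i\wedge\omega_k,\omega_j\wedge\omega_l\rangle\bigr|^2.$$

Fix a volume form $dV$ on $Z$. At a point $z$, choose a $(2,0)$-covector $\sigma$
with $\sigma\wedge\bar\sigma=dV$, and write
$(\omega_i\wedge\omega_k)(z)=f_{ik}(z)\,\sigma$. The products
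$f_{ik}\bar f_{jl}$ do not depend on $\sigma$, and
$\langle\omega_i\wedge\omega_k,\omega_j\wedge\omega_l\rangle
=\int_Zf_{ik}\bar f_{jl}\,dV$. Substituting this into the conjugate factor of
each term of $\Sigma$, we get
$$\Sigma=\int_Z\Bigl\|\sum_{i,k}\overline{f_{ik}(z)}\;
\omega_i\wedge\omega_k\Bigr\|^2dV(z).$$
Since $Z$ is a surface, the skew matrix $(f_{ik}(z))$ has rank at most two. So
$\overline{f_{ik}(z)}=\lambda(x_iy_k-x_ky_i)$ for some $\lambda\in\CC$ and some
orthonormal vectors $x,y$, all depending on $z$. By \eqref{eq-decomposable}, the
integrand is
$$4|\lambda|^2\,\|\omega_x\wedge\omega_y\|^2\leq\frac{8(d-1)}d\,|\lambda|^2
=\frac{4(d-1)}d\sum_{i,k}|f_{ik}(z)|^2.$$
The integral of $\sum_{i,k}|f_{ik}|^2$ is $d(d-1)$, by \eqref{eq-balanced}.
Therefore $\Sigma\leq4(d-1)^2$, that is, $\sum\nu_a^2\leq3(d-1)^2$. By
\eqref{eq-trace}, the number of non-zero $\nu_a$ is at least
$$\frac{(\sum\nu_a)^2}{\sum\nu_a^2}\geq\frac{(d+1)^2}3.$$

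\begin{paso}
The form $\beta$ has rank at most $\rho$.
\end{paso}

The classes $N_A$ lie in the span of the classes $p^*N(w)$, $w\in W$. By
Lemma~\ref{lem-forms}, each $N(w)$ is orthogonal to $\tilde\cC$ and to every $E_Q$
which is not a rupture component. Since $\tilde\cC$ and all the $E_Q$ form a basis
of $H^2(Y;\RR)$, these conditions define a subspace of dimension $\rho$. Together
with Step~\ref{step-rank}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Put $k:=d(\chi)+1$. We have to show that $k^3\leq36n^2$. Theorem~\ref{thm-class}
gives $k\leq n$, which settles the case $k\leq36$. If $k>36$, then
Propositions~\ref{prop-lower} and~\ref{prop-upper} give
$$1+\frac{k^2}3\leq\frac{10n^2}k+72.$$
Since $n\geq k>36$, we conclude that $k^3\leq30n^2+213k\leq36n^2$.
\end{proof}

\section{Applications}\label{sec-appl}

\begin{proof}[Proof of Corollary~\ref{cor-alex}]
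The roots of the Alexander polynomial of an irreducible curve are $n$-th roots of
unity $\zeta\neq1$, and the Alexander module is semisimple over $\CC$;
see~\cite{Libgober-Duke,Libgober-char}. So the multiplicity of $\zeta$ is the
depth of the character $\chi$ which sends the meridians to $\zeta$. By
Theorem~\ref{thm-main}, it is enough to see that $d(\chi)\leq1$ when $\chi$ is of
pencil type. This is known, cf.~\cite{Kulikov}, and we recall the argument.

The map $\PP^2\dashrightarrow B/G$ is a pencil with irreducible general member.
We have $d(\chi)=s-2$, where $s$ is the number of branch points of $B\to B/G$.
The curve $\cC$ is contained in at most one member. Any other member over a
branch point is a multiple curve, because $Z\to\PP^2$ is unramified outside
$\cC$. A pencil of plane curves with irreducible general member has at most two
multiple members \cite[Section~2.2]{CL}. Hence $s\leq3$.
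\end{proof}

The link between depth and Mordell--Weil groups found in~\cite{CL} gives a second
consequence.

\begin{corollary}
Let $E$ be a non-constant isotrivial elliptic curve over $\CC(\PP^2)$, and let $n$
be the degree of its reduced curve of bad reduction. Then either
$$\rank E\bigl(\CC(\PP^2)\bigr)\leq2\,(6n)^{2/3}-2,$$
or $E$ and all its rational points are pulled back by one rational map
$\PP^2\dashrightarrow\PP^1$.
\end{corollary}

\begin{proof}
Let $\cC$ be the curve of bad reduction. Then $E$ is the twist of a complex
elliptic curve $E_0$ by a non-coordinate character $\chi$ of $\pi_1(X)$, with
image $G\subset\operatorname{Aut}(E_0)$. The rational points of $E$ are the
equivariant morphisms $Z\to E_0$. Up to the finitely many constant ones, they
inject into $\operatorname{Hom}_G\bigl(H^1(E_0;\QQ),H^1(Z;\QQ)\bigr)$, which has
dimension $2d(\chi)$. If $\chi$ is not of pencil type, Theorem~\ref{thm-main}
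applies. Otherwise the differential of each such morphism is pulled back from
$B$, and so the morphism factors through $B$.
\end{proof}

Finally, we turn to coordinate characters, which include the essential
coordinate components of~\cite{ACC}.

\begin{corollary}\label{cor-coord}
Let $\chi\neq1$ be a torsion character with exactly $u$ coordinates equal to $1$.
Let $\cC_\chi$ be the union of the remaining components, and let $n_\chi$ and
$n_\chi^*$ be its degree and class. Then
$$d(\chi)+1\leq\frac{n_\chi^2}{n_\chi+n_\chi^*}+u.$$
Moreover, $d(\chi)+1\leq(6n_\chi)^{2/3}+u$ unless $H^1(Z;\CC)_\chi\neq0$ and
$\chi$ is of pencil type.
\end{corollary}

\begin{proof}
The space $H^1(Z;\CC)_\chi$ is a birational invariant of the cover. By
Lemma~\ref{lem-gysin}, its dimension is the depth of $\chi$ as a non-coordinate
character of $\cC_\chi$, and $d(\chi)$ exceeds this dimension by at most $u$.
Now apply Theorems~\ref{thm-class} and~\ref{thm-main} to $\cC_\chi$.
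\end{proof}

\begin{example}
The term $u$ cannot be lowered. Let $\cC$ be the union of a smooth conic
$\{f=0\}$ and $u\geq2$ conics $\{f=\ell_j^2\}$, where the $\ell_j$ are general
linear forms. Let $\chi=(-1,1,\dots,1)$. The double cover is birational to the
quadric $z^2=f$, so $H^1(Z;\CC)=0$. The forms
$$d\log\frac{z-\ell_j}{z+\ell_j},\qquad j=1,\dots,u,$$
are anti-invariant and have independent residues. Hence $d(\chi)=u$, and the
first inequality of Corollary~\ref{cor-coord} is an equality. These forms are not
pulled back from a common curve, because $\ell_1/z$ and $\ell_2/z$ are
algebraically independent. Since $u=n/2-1$, coordinate characters can have depth
linear in the degree without a single pencil accounting for it. By
Theorem~\ref{thm-main}, non-coordinate torsion characters cannot.
\end{example}

\end{document}
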